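\documentclass[11pt]{article}
\usepackage{mathptmx,amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\zo}{\{0,1\}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Fix}{\mathrm{Fix}}

\begin{document}

\title{Short programs need long seeds\\ against non-commutative side information}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Compressing an $n$-bit string to nearly its shortest description is closely tied to extractors with a short seed and small entropy loss. With error $\eps$, seed length $O(\log n+\log\frac1\eps)$ is achievable non-explicitly, while the standard explicit constructions pay the product of the two terms. We prove that the product is necessary when the side information ranges over von Neumann algebras with a trace, a model that contains classical and quantum side information and in which Trevisan's extractor is secure. For min-entropy $n/2$, entropy loss at most $\sqrt n$ and error $1/n$, every extractor in this model has seed length $\Omega(\log^2n)$. The same bound holds for the overhead of every probabilistic compressor. As a consequence, quantum-proof extractors with optimal parameters do not exist unless some hyperbolic group fails to be hyperlinear.
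\end{abstract}

\section{Introduction}

A shortest program for a string $x$ cannot be computed, but a nearly shortest one can be located in a short list. Bauwens, Makhlin, Vereshchagin and Zimand~\cite{bmvz} constructed a computable list with $|x|^2$ entries that contains a program of length $C(x)+O(1)$. They also gave a polynomial-time construction with polynomial size and logarithmic overhead, and Teutsch~\cite{teu} and Zimand~\cite{zim} reduced this overhead to a constant. The tool that the authors of~\cite{bmvz} would have liked to use is an explicit extractor with logarithmic seed that loses no entropy. Lacking one, they used graphs in which a single neighbor of $x$ is guaranteed to be good.

The missing extractor is needed as soon as we want \emph{most} neighbors to be good. Bauwens and Zimand~\cite{bz} compress a string to any given length slightly above its complexity, with failure probability $\eps$. Their overhead is $O(\log(n/\eps))$ without a time bound, and $O(\log n\cdot\log(n/\eps))$ in polynomial time. The gap comes from extractors. For min-entropy $k$ and entropy loss $2\log(1/\eps)+O(1)$, the optimal seed length is $\log(n-k)+2\log(1/\eps)+O(1)$~\cite{rt}, whereas the construction of Guruswami, Umans and Vadhan~\cite{guv} uses $\log n+O(\log k\cdot\log(k/\eps))$ bits. Dvir, Kopparty, Saraf and Sudan~\cite{dkss} obtain a logarithmic seed at the price of losing $k/\mathrm{polylog}(n)$ bits.

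We show that a product of two logarithms is forced on every construction, explicit or not, that tolerates sufficiently general side information. To state this we need some definitions. Logarithms are binary.

A \emph{tracial algebra} $(\cA,\tau)$ is a von Neumann algebra with a faithful normal trace such that $\tau(1)=1$. Put $\|a\|_1=\tau(|a|)$. Three examples should be kept in mind: functions on a probability space with the expectation, square matrices with the normalized trace, and the algebra of a discrete group. A \emph{measurement} is a finite family of positive elements with sum $1$.

\begin{definition}
A \emph{source} is a family $(a_x)_{x\in\zo^n}$ of positive elements with $\sum_x\tau(a_x)=1$. It has \emph{min-entropy at least $k$} if $\sum_x\tau(a_xE_x)\le2^{-k}$ for every measurement $(E_x)$. Let $\Ext:\zo^n\times\zo^d\to\zo^m$ and $p_x(w)=\Pr_y[\Ext(x,y)=w]$. We call $\Ext$ a \emph{tracial $(k,\eps)$-extractor} if, for every such source in every tracial algebra,
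\[
\frac12\sum_{w\in\zo^m}\Bigl\|\sum_xp_x(w)\,a_x-2^{-m}\sum_xa_x\Bigr\|_1\le\eps .
\]
\end{definition}

Commutative algebras give ordinary extractors, up to a constant factor in $\eps$. Matrix algebras give quantum-proof extractors~\cite{krs,dpvr}. Side information in arbitrary von Neumann algebras was studied by Berta, Furrer and Scholz~\cite{bfus}, and our lower bounds hold all the more in their model. The seed is not shown to the distinguisher, so the bounds also cover strong extractors.

We begin with the main result. Throughout, $\kappa=\min\{k,n-k\}$ is positive and $\Delta\ge0$ is an integer.

\begin{theorem}\label{t:ext}
Let $\eps\le1/32$. Every tracial $(k,\eps)$-extractor with seed length $d$ and output length at least $k-\Delta$ satisfies
\[
d\ \ge\ \frac1{10}\,\log\frac1{32\eps}\cdot\Bigl(\log\frac{\kappa}{\Delta+d+5}-11\Bigr).
\]
\end{theorem}

For example, let $k=n/2$ and $\Delta\le\sqrt n$. Then
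\[
d=\Omega\bigl(\log n\cdot\log(1/\eps)\bigr)\qquad\text{for }2^{-n^{1/4}}\le\eps\le1/64 .
\]
For $\eps\le1/n$ this is the order of the seed length in~\cite{guv}. Also, every function with seed length $O(\log n)$ and this output length can be attacked with constant advantage. This includes the random functions that are optimal classical extractors.

The same phenomenon occurs for short programs. A classical decoder holds a list of at most $2^k$ suspects, such as the strings of complexity less than $k$, and must recognize $x$ from a fingerprint. We let the events ``$x$ is a suspect'' be projections that need not commute.

\begin{definition}
A \emph{list} is a nonempty set $S\subseteq\zo^n$ together with nonzero projections $(Q_x)_{x\in S}$ of equal trace. If the true string is $x$, the decoder holds the state $\omega_x(a)=\tau(Q_xa)/\tau(Q_x)$. The \emph{size} of the list is $\max_{x\in S}\sum_{x'\in S}\omega_x(Q_{x'})$.

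A \emph{tracial $(k,\eps)$-compressor with overhead $\Delta$} maps each $x\in\zo^n$ to a random $w\in\zo^{k+\Delta}$, with some probabilities $p_x(w)$. For every list of size at most $2^k$ there must be measurements $(E^w_x)_{x\in S}$, one for each $w$, such that
\[
\frac1{|S|}\sum_{x\in S}\sum_wp_x(w)\,\omega_x(E^w_x)\ge1-\eps .
\]
\end{definition}

In the commutative case the size is the largest expected number of suspects given $x$, and overhead $O(\log(n/\eps))$ suffices~\cite{bz}.

\begin{theorem}\label{t:comp}
Let $\eps\le1/32$. The overhead of every tracial $(k,\eps)$-compressor satisfies
\[
\Delta+2\ \ge\ \frac1{10}\,\log\frac1{32\eps}\cdot\Bigl(\log\frac{\kappa}{\Delta+5}-11\Bigr).
\]
\end{theorem}

\noindent
The compressor may use any amount of time and of private randomness. For $k=n/2$ and $\eps=1/n$ the bound is $\Omega(\log^2n)$, the order of the polynomial-time overhead in~\cite{bz}.

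The model is not so strong that short seeds are impossible. De, Portmann, Vidick and Renner~\cite{dpvr} proved that Trevisan's extractor~\cite{tre,rrv} is quantum-proof. Their argument carries over, and we include it because it shows that Theorem~\ref{t:ext} is within a factor $O(\log n)$ of the truth in the example above with $\eps=1/n$.

\begin{theorem}\label{t:up}
Let $\eps<1/2$ and $m=k-\lceil2\log(k/\eps)\rceil\ge1$. There is an explicit tracial $(k,\eps)$-extractor with output length $m$ and seed length $O(\log n\cdot\log^2(n/\eps))$.
\end{theorem}

Next we turn to finite-dimensional side information. It is not known whether quantum-proof extractors can match the optimal classical parameters; see~\cite{bfas}. Gavinsky et al.~\cite{gkkrw} exhibited a particular extractor that fails against quantum storage. Cheng and Wu~\cite{cw} recently constructed quantum-proof extractors for min-entropy $n-a$ with seed length $O(\log(a/\eps))$ and loss $O(a+\log(1/\eps))$. This leaves open the range $\Delta\ll\kappa$ considered here. We know of no earlier lower bound, valid for all extractors with quantum side information, that exceeds the classical one of~\cite{rt}.

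\begin{theorem}\label{t:fin}
If every hyperbolic group is hyperlinear, then Theorems~\ref{t:ext} and~\ref{t:comp} remain true when only matrix algebras are allowed in the definitions.
\end{theorem}

\noindent
Residually finite groups and sofic groups are hyperlinear. Thus an existence proof for optimal quantum-proof extractors, even a probabilistic one, would produce a hyperbolic group with none of these three properties.

We should say what is not proved. We neither construct nor exclude the explicit classical extractor sought in~\cite{bmvz}. Theorem~\ref{t:ext} shows that, for vanishing error, its analysis must use something that fails in tracial algebras. For fixed $\eps$ our bound is only logarithmic, with a coefficient that tends to infinity as $\eps\to0$. Finally, the statement for matrix algebras is conditional.

\smallskip
\textbf{Technical overview.}
View an extractor or a compressor as a bipartite graph of left degree $2^d$. A classical attack is a set of $2^k$ left nodes that sends many edges into few right nodes. Call two right nodes $r$-close if they share about a $2^{-r}$ fraction of their neighbors. Attacking one neighbor of each $x$, together with the neighbors $r$-close to it, costs $O(r)$ bits of entropy. Classically, the costs for different neighbors add up. The main point is that with non-commuting side information any number of pairwise \emph{far} neighbors can be attacked for a total cost of $O(r)$ bits.

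There are $T=\Omega(\log n)$ scales $r$ to choose from. A ball of neighbors of $x$ can grow only by a factor $2^d$ over all these scales, so at some scale it grows by at most $2^{2d/T}$. At that scale, balls with far centers cover an $\Omega(2^{-2d/T})$ fraction of the edges. The attack therefore gives $\eps=\Omega(2^{-2d/T})$, which is the claimed bound.

To build the attack we sample $2^{k+4r}$ left nodes. Because the centers are far apart, they form a hypergraph without short cycles. We assign a plane over a finite field to each left node and a line in that plane to each of its centers. Since there are no short cycles, these abelian groups can be glued into one group without collapse. The side information lives in the algebra of that group.

Gluing local commutative solutions into a group is the idea behind the solution groups of Cleve, Liu and Slofstra~\cite{cls}. The absence of collapse comes from the theory of non-positively curved complexes of groups, due to Gersten, Stallings and Haefliger~\cite{sta,bh}. Pairwise independence on hypergraphs of large girth is familiar from lower bounds for semidefinite programs~\cite{bck}.

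\smallskip
\textbf{Paper organization.}
Section~\ref{s:graphs} states a theorem on bipartite graphs and derives Theorems~\ref{t:ext} and~\ref{t:comp} from it. Theorem~\ref{t:up} is proved in Section~\ref{s:ub}, and the theorem on graphs in Section~\ref{s:lb}. Section~\ref{s:app} contains the proof of Theorem~\ref{t:fin}.

\section{Side information and bipartite graphs}\label{s:graphs}

A \emph{$d$-weighted graph} is a bipartite graph with left set $\zo^n$ and right set $\zo^m$ in which every edge $(x,w)$ has a weight $p_x(w)\ge2^{-d}$. We require that the total weight at each left node is at most $1$, and that its average over the left nodes is at least $1/2$.

In the next theorem the projections $Q_x$ play the role of a set of about $2^k$ left nodes. The elements $B_w$ play the role of a much smaller set of right nodes that receives many of its edges.

\begin{theorem}[Combinatorial version of Theorems~\ref{t:ext} and~\ref{t:comp}]\label{t:graph}
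Let $u\ge5$ and $T\ge2$ be integers with $d\le u$, $|m-k|\le u$ and $\kappa\ge32^Tu$. Put $\Lambda=2^{2d/T}$. For every $d$-weighted graph there are a hyperbolic group $\Gamma$, a list $(Q_x)_{x\in S}$ and positive elements $(B_w)_{w\in\zo^m}$ in the algebra of $\Gamma$ such that:
\begin{enumerate}
\item[(a)] $\tau(Q_x)=2^k/|S|$ for all $x\in S$, and the list has size less than $2^{k+2}$;
\item[(b)] the edges $(x,w)$ with $x\in S$ and $Q_x\le B_w$ have total weight at least $|S|/(8\Lambda)$;
\item[(c)] $\sum_w\tau(B_w)$ and all the sums $\sum_w\omega_x(B_w)$, $x\in S$, are less than $2^{\min\{k,m\}-2u}$.
\end{enumerate}
\end{theorem}

Call the edges in (b) \emph{captured}. Since $\Lambda\le2^d\le2^u$ and $u\ge5$, we have
\begin{equation}\label{e:small}
2^{-2u}\le\frac1{32\Lambda}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{t:ext}]
Put $u=\Delta+d+5$. We may assume $\log(\kappa/u)>11$, since otherwise the claimed bound is not positive. Truncating the output does not increase the error, so assume $m=k-\Delta$. The nonzero probabilities $p_x(w)$ define a $d$-weighted graph. Apply Theorem~\ref{t:graph} with $T=\lfloor\frac15\log(\kappa/u)\rfloor\ge2$.

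Let $a_x=2^{-k}Q_x$ for $x\in S$, and $a_x=0$ otherwise. By (a) this is a source. It has min-entropy at least $k$, because $\sum_x\tau(a_xE_x)\le2^{-k}\sum_x\tau(E_x)=2^{-k}$.

Define the tests $F_w=B_w(1+B_w)^{-1}$. Then $0\le F_w\le1$ and $F_w\le B_w$. The function $t/(1+t)$ is operator monotone, so $F_w\ge Q_x/2$ for every captured edge, and hence $\omega_x(F_w)\ge1/2$. The differences in the definition of an extractor have total trace zero. Testing them against the $F_w$ gives
\[
\eps\ \ge\ \frac1{|S|}\sum_{x\in S}\sum_w\bigl(p_x(w)-2^{-m}\bigr)\,\omega_x(F_w)
\ \ge\ \frac1{16\Lambda}-2^{-2u}\ \ge\ \frac1{32\Lambda},
\]
by (b), (c) and~\eqref{e:small}. Thus $d\ge\frac T2\log\frac1{32\eps}$. It remains to note that $T\ge(\log(\kappa/u)-5)/5$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:comp}]
Put $m=k+\Delta$, $d=\Delta+2$ and $u=\Delta+5$. Again assume $\log(\kappa/u)>11$. Keep as edges the pairs $(x,w)$ with $p_x(w)\ge2^{-d}$.

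We first check that this graph is $d$-weighted. Partition $\zo^n$ into sets of $2^k$ strings. Each set is a list of size $2^k$ in the algebra $\mathbb C$, with all $Q_x=1$. For such a list, the pairs that are not edges contribute at most $2^{-k}2^m2^{-d}=1/4$ to the probability of success. So the average weight at a left node is at least $1-\eps-1/4\ge1/2$.

Apply Theorem~\ref{t:graph} with $k'=k-2$ in place of $k$ and with $T=\lfloor\frac15\log(\kappa/2u)\rfloor\ge2$. This is allowed because $\min\{k',n-k'\}\ge\kappa/2$. The resulting list has size less than $2^k$, so the compressor has a decoder $(E^w_x)$ for it. For a captured edge,
\[
\frac{\omega_x(E^w_x)}{|S|}=2^{-k'}\tau(Q_xE^w_x)\le2^{-k'}\tau(B_wE^w_x).
\]
Sum this over the captured edges, using $p_x(w)\le1$ and $\sum_xE_x^w=1$. The probability that $(x,w)$ is captured and decoding succeeds is at most $2^{-k'}\sum_w\tau(B_w)<2^{-2u}$. Therefore
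\[
\eps\ge\frac1{8\Lambda}-2^{-2u}\ge\frac1{32\Lambda}.
\]
Hence $\Delta+2\ge\frac T2\log\frac1{32\eps}$, and $T\ge(\log(\kappa/u)-6)/5$.
\end{proof}

\section{The upper bounds}\label{s:ub}

The arguments in this section are known for matrices~\cite{kt,dpvr}. We check that they use only the trace.

Let $(c_z)_{z\in\zo^\ell}$ be a $\delta$-biased family in $\zo^n$. This means that $|\mathbb E_z(-1)^{\langle c_z,x\rangle}|\le\delta$ for all $x\ne0$. Explicit families with $\ell=O(\log(n/\delta))$ are given in~\cite{nn}.

\begin{lemma}\label{l:bit}
If a source has min-entropy at least $\log(1/\beta)$, then
\[
\mathbb E_z\Bigl\|\sum_x(-1)^{\langle c_z,x\rangle}a_x\Bigr\|_1\le\sqrt{\beta+\delta}.
\]
\end{lemma}

\begin{proof}
Fix $\eta>0$. Let $s=\eta+\sum_xa_x$ and $E_x=s^{-1/2}a_xs^{-1/2}$, so that $\sum_xE_x\le1$. For self-adjoint $f$, H\"older's inequality gives
\[
\|f\|_1^2\le\tau(s)\,\tau(s^{-1/2}fs^{-1/2}f).
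\]
So the mean square of the norm in the lemma is at most
\[
(1+\eta)\sum_{x,x'}\tau(E_xa_{x'})\,\mathbb E_z(-1)^{\langle c_z,x+x'\rangle}.
\]
The numbers $\tau(E_xa_{x'})$ are nonnegative and have sum at most $1$. Those with $x=x'$ have sum at most $\beta$. The expression is thus at most $(1+\eta)(\beta+\delta)$. Let $\eta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:up}]
Take $\delta=(\eps/k)^2$. Raz, Reingold and Vadhan~\cite{rrv} construct sets $I_1,\dots,I_m\subseteq\{1,\dots,d\}$ of size $\ell$, with $d=O(\ell^2\log2m)$, such that $\sum_{j<i}2^{|I_i\cap I_j|}\le m$ for all $i$. Let the $i$th bit of $\Ext(x,y)$ be $\langle c_z,x\rangle$, where $z$ is the restriction of $y$ to $I_i$.

For fixed $y$, let $b_\pi$ be the sum of the $a_x$ for which $\Ext(x,y)$ begins with $\pi$. Replacing the output bits by uniform ones, one at a time, bounds the error by
\[
\frac12\sum_{i=1}^m\mathbb E_y\sum_{\pi\in\zo^{i-1}}\|b_{\pi0}-b_{\pi1}\|_1 .
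\]
Fix $i$ and the bits of $y$ outside $I_i$. As functions of $z$, the first $i-1$ output bits are described by a table $t(x)$ of at most $m$ bits. By the triangle inequality, the inner sum is at most
\[
\sum_t\Bigl\|\sum_{x:\,t(x)=t}(-1)^{\langle c_z,x\rangle}a_x\Bigr\|_1 .
\]
This is the norm of Lemma~\ref{l:bit} in a direct sum of copies of $\cA$, one for each table, with $a_x$ rescaled and placed in the copy $t(x)$. Each copy contributes at most $2^{-k}$ to the probability of guessing $x$, so we may take $\beta=2^{m-k}\le\delta$. The error is at most $\frac m2\sqrt{2\delta}\le\eps$.
\end{proof}

\begin{remark}
With \emph{shared} randomness, overhead $\log(1/\eps)+O(1)$ suffices for all lists of size at most $2^k$, so size has its usual operational meaning. Send the value $w$ of a shared pairwise independent hash function. Let $s$ be $\eta$ plus the sum of the $Q_{x'}$ with hash value $w$, and decode with $E^w_x=s^{-1/2}Q_xs^{-1/2}$, completed arbitrarily to a measurement. The inequalities of Cauchy--Schwarz and Jensen give
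\[
\omega_x(E^w_x)\ge\omega_x(s^{-1/2})^2\ge1/\omega_x(s).
\]
The expectation of $\omega_x(s)$ is at most $1+\eta+2^{-\Delta}$, so the error is at most $\eta+2^{-\Delta}$. Theorem~\ref{t:comp} therefore measures the cost of doing without the shared hash function.
\end{remark}

\section{The lower bounds}\label{s:lb}

This section proves Theorem~\ref{t:graph}. Write $N=2^n$, $M=2^m$, $D=2^d$ and $b=ND/M$. Since $m\le k+u\le n$, the number $b$ is an integer.

Every left node has degree at most $D$. Split each right node into as few copies as possible, each of degree at most $b$, distributing its edges among the copies and keeping their weights. There are now at most $M+ND/b=2M$ right nodes. In Section~\ref{s:hyp} we work in this split graph.

\subsection{A hypergraph without short cycles}\label{s:hyp}

Two right nodes are \emph{$r$-close} if they are equal or have at least $b2^{-r}$ common neighbors. For a fixed right node $w$, the numbers of neighbors it shares with the other right nodes add up to at most $bD$. Hence
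\begin{equation}\label{e:ball}
\text{at most }D2^r+1\le2D2^r\text{ right nodes are $r$-close to }w.
\end{equation}

Let $(Z_x)_{x\in S}$ be a family of sets. A \emph{cycle of length $\ell\ge2$} consists of distinct indices $x_1,\dots,x_\ell$ and distinct elements $v_1,\dots,v_\ell$ with $v_i\in Z_{x_i}\cap Z_{x_{i+1}}$, where $x_{\ell+1}=x_1$.

\begin{lemma}\label{l:hyp}
There are an integer $r$ with $5u\le r\le\kappa/6$, a set $S$ of $2^{k+4r}$ left nodes, and for each $x\in S$ a set $Z_x$ of neighbors of $x$, such that:
\begin{enumerate}
\item[(1)] the family $(Z_x)_{x\in S}$ has no cycle of length at most $6$;
\item[(2)] each $Z_x$ meets at most $2^{k+2r}$ of the others;
\item[(3)] the edges $(x,w)$ with $x\in S$ and $w$ $r$-close to an element of $Z_x$ have total weight at least $|S|/(8\Lambda)$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Choosing the scale.} Let $r_j=5u\cdot32^j$ for $0\le j\le T$. For an edge $(x,w)$, let $\mu_j(x,w)$ be the total weight of the edges $(x,v)$ with $v$ $r_j$-close to $w$. Then
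\[
2^{-d}\le\mu_0(x,w)\le\dots\le\mu_T(x,w)\le1 .
\]
Say that the edge is \emph{tame at $j<T$} if $\mu_{j+1}(x,w)\le\Lambda\mu_j(x,w)$. Since $\Lambda^{T/2}=2^d$, every edge is tame at $T/2$ or more indices. So for some $j$, the weight $t(x)$ of the edges at $x$ that are tame at $j$ has average at least $1/4$ over all left nodes. Fix this $j$ and put $r=r_j$ and $R=r_{j+1}=32r$. We have $r\le5\kappa/32\le\kappa/6$.

\emph{Choosing the centers.} For each left node $x$, consider the neighbors joined to it by tame edges. Let $Z_x$ be a maximal set of such neighbors in which no two distinct nodes are $R$-close. By maximality and tameness,
\begin{equation}\label{e:vitali}
t(x)\le\sum_{v\in Z_x}\mu_{j+1}(x,v)\le\Lambda\sum_{v\in Z_x}\mu_j(x,v).
\end{equation}

Call $x$ \emph{irregular} if it has neighbors $w,v,v'$ such that $v$ and $v'$ are $r$-close to $w$ but not $R$-close to each other. By~\eqref{e:ball} there are at most $2M(2D2^r)^2$ such triples of right nodes, and each has fewer than $b2^{-R}$ common neighbors. The fraction of irregular left nodes is therefore at most
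\[
8D^3\,2^{2r-R}\le2^{-r}.
\]
If $x$ is not irregular, none of its neighbors is $r$-close to two elements of $Z_x$. In that case~\eqref{e:vitali} shows that the edges $(x,w)$ with $w$ $r$-close to an element of $Z_x$ have weight at least $t(x)/\Lambda$.

\emph{Sampling.} Let $S$ be a uniformly random set of $J=2^{k+4r}\le N$ left nodes. Given that $x\in S$, any $i$ other specified nodes all belong to $S$ with probability at most $(J/N)^i$. Note that
\[
bJ/N=2^{d+k-m+4r}\le2^{2u+4r}\le2^{5r}.
\]

We count the cycles of length $\ell$ with $x_1=x$ in the family of all the sets $Z_{x'}$, $x'\in\zo^n$. There are at most $D^\ell b^{\ell-2}$ ways to choose $v_\ell$ and then $v_1,x_2,v_2,\dots,x_{\ell-1},v_{\ell-1}$. The nodes $v_{\ell-1}$ and $v_\ell$ must be distinct elements of $Z_{x_\ell}$, so they are not $R$-close. This leaves fewer than $b2^{-R}$ choices for their common neighbor $x_\ell$. Given $x\in S$, the probability that $x$ lies on a cycle of length at most $6$ within $S$ is thus at most
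\[
\sum_{\ell=2}^6D^\ell\,(bJ/N)^{\ell-1}\,2^{-R}\le5\cdot2^{6u+25r-32r}\le2^{-r}.
\]

Also, the expected number of other $x'\in S$ with $Z_x\cap Z_{x'}\ne\emptyset$ is at most $DbJ/N\le2^{6r}$. Since $k\ge6r$, this number exceeds $2^{k+2r}$ with probability at most $2^{-r}$.

Call $x\in S$ \emph{spoiled} if it is irregular or if one of these two events occurs. As $t(x)\le1$,
\[
\mathbb E\Bigl[\frac1J\sum_{x\in S\text{ not spoiled}}t(x)\Bigr]\ge\frac14-3\cdot2^{-r}\ge\frac18 .
\]
Fix an $S$ for which the expression in brackets is at least $1/8$. Replace $Z_x$ by the empty set for every spoiled $x$. Now (1), (2) and (3) hold.
\end{proof}

\subsection{A group for the hypergraph}

We use the following result~\cite[Theorem II.12.28]{bh}, specialized to dimension two. A \emph{simple complex of groups} over a finite poset $P$ assigns a group to each element and compatible embeddings to the relations $p<p'$. Here the group of $p$ embeds in that of $p'$. Let $Y$ be the simplicial complex of chains of $P$. The group of a simplex is the group of its least element.

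Each vertex $p$ of $Y$ has a \emph{local link}, which is a graph. Its vertices are the pairs consisting of an edge of $Y$ at $p$ and a coset of that edge's group in the group of $p$. Its edges are the analogous pairs for triangles. Incidence is given by inclusion. The length of an edge of the local link is the angle of its triangle at $p$.

\begin{theorem}[\cite{bh}]\label{t:bh}
Suppose that $Y$ is two-dimensional and simply connected, and that it is metrized by hyperbolic triangles so that no local link contains a cycle shorter than $2\pi$. Then all the groups embed in their direct limit $\Gamma$. Moreover, $\Gamma$ acts by simplicial isometries on a $\mathrm{CAT}(-1)$ complex $\widetilde Y\supseteq Y$. Every orbit meets $Y$ in exactly one point, and the stabilizer of each simplex of $Y$ is the group assigned to it.
\end{theorem}

\begin{lemma}\label{l:group}
Let $q$ be a prime power. Let $(Z_x)_{x\in S}$ be a finite family of sets with at most $q$ elements each and with no cycle of length at most $6$. Then there is a hyperbolic group $\Gamma$ with subgroups $G_x$ of order $q^2$ for $x\in S$, and $H_v$ of order $q$ for $v\in\bigcup_xZ_x$, such that:
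\begin{enumerate}
\item[(1)] $H_v\subseteq G_x$ if $v\in Z_x$, and $H_v\cap G_x$ is trivial otherwise;
\item[(2)] for $x\ne x'$, the group $G_x\cap G_{x'}$ has order at most $q$, and it is trivial if $Z_x\cap Z_{x'}=\emptyset$.
\end{enumerate}
\end{lemma}

\begin{proof}
Add a new private element to each $Z_x$, so that no set is empty. This creates no cycles and no new intersections.

Let $P$ consist of a least element $o$, the elements $v$ and the indices $x$, with $v<x$ when $v\in Z_x$. Assign the trivial group to $o$, a copy $H_v$ of the additive group $\mathbb F_q$ to $v$, and a copy $G_x$ of $\mathbb F_q^2$ to $x$. Embed the groups $H_v$, $v\in Z_x$, as distinct lines through the origin of $G_x$. There are $q+1$ such lines, so this is possible.

The complex $Y$ is the cone with apex $o$ over the incidence graph of the family, and is therefore simply connected. Its triangles are $(o,v,x)$ with $v\in Z_x$. Make each a hyperbolic triangle with angles $\pi/7$ at $o$, $\pi/2$ at $v$ and $\pi/3$ at $x$. The local links are as follows.
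\begin{itemize}
\item At $o$ we get the incidence graph. Its cycles have at least $14$ edges.
\item At $v$ we get the complete bipartite graph between the elements of $H_v$ and the indices $x$ with $v\in Z_x$. Its cycles have at least $4$ edges.
\item At $x$ we get the incidence graph of the points of $G_x$ and the affine lines parallel to some $H_v$, $v\in Z_x$. Two lines share at most one point, so its cycles have at least $6$ edges.
\end{itemize}
In each case the cycles have length at least $2\pi$, and Theorem~\ref{t:bh} applies. The group $\Gamma$ acts cocompactly and with finite stabilizers on a locally finite $\mathrm{CAT}(-1)$ complex, so it is hyperbolic.

It remains to compute the intersections. Let $\rho:\widetilde Y\to Y$ send each point to the point of $Y$ in its orbit. Take $g\ne1$. Since $\rho$ is injective on simplices, the fixed set $\Fix(g)$ is a subcomplex. It is convex, hence connected. The simplices containing $o$ have trivial stabilizers. So $\Fix(g)$ is a graph whose edges project to edges of the form $[v,x]$.

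Consider a vertex $hx$ of $\Fix(g)$, where $h\in\Gamma$. Because $G_x$ is abelian, every edge at $hx$ that projects to $[v,x]$ has stabilizer $hH_vh^{-1}$. Distinct lines of $G_x$ intersect trivially. Hence all the edges of $\Fix(g)$ at $hx$ project to the same edge of $Y$. It follows that, along any path in $\Fix(g)$, all the edges project to edges $[v,\cdot]$ for one and the same $v$.

If $g\in H_v\cap G_x$, join $v$ to $x$ by a path in $\Fix(g)$. Its last edge projects to $[v,x]$, so $v\in Z_x$. This proves (1).

If $g\in G_x\cap G_{x'}$ with $x\ne x'$, join $x$ to $x'$ in the same way. We find $v\in Z_x\cap Z_{x'}$, and the first edge of the path shows that $g\in H_v$. There is at most one such $v$, as the family has no cycle of length $2$. This proves (2).
\end{proof}

\subsection{Proof of Theorem~\ref{t:graph}}

Take $r$, $S$ and $(Z_x)$ from Lemma~\ref{l:hyp}. Put $q=2^{2r}$, which is at least $D$, and take $\Gamma$ from Lemma~\ref{l:group}. The algebra of $\Gamma$ is generated by the left translations on $\ell^2(\Gamma)$. Its trace is $1$ on the identity and $0$ on every other group element.

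For a finite subgroup $H$, the average $P_H=|H|^{-1}\sum_{h\in H}h$ is a projection. We have $P_{H'}\le P_H$ when $H\subseteq H'$, and
\[
\tau(P_H)=\frac1{|H|},\qquad\tau(P_HP_{H'})=\frac{|H\cap H'|}{|H|\,|H'|}.
\]
For $x\in S$ and a right node $w$ of the original graph, define
\[
Q_x=P_{G_x},\qquad B_w=\sum_{w'}\ \sum_{v}P_{H_v}.
\]
Here $w'$ ranges over the copies of $w$ in the split graph, and $v$ ranges over the elements of $\bigcup_xZ_x$ that are $r$-close to $w'$.

\emph{Part (a).} We have $\tau(Q_x)=q^{-2}=2^k/|S|$ and $\omega_x(Q_{x'})=|G_x\cap G_{x'}|/q^2$. By item (2) of both lemmas, the list has size at most
\[
1+2^{k+2r}/q+|S|/q^2=1+2^{k+1}<2^{k+2}.
\]

\emph{Part (b).} Suppose that an edge joins $x\in S$ to a copy $w'$ of $w$, and that $w'$ is $r$-close to some $v\in Z_x$. Then $Q_x\le P_{H_v}\le B_w$. So all the edges in Lemma~\ref{l:hyp}(3) are captured.

\emph{Part (c).} By~\eqref{e:ball}, the sum $\sum_wB_w$ consists of at most $4MD2^r$ projections $P_{H_v}$, each of trace $1/q$. If $v\notin Z_x$, then Lemma~\ref{l:group}(1) gives $\omega_x(P_{H_v})=1/q$ as well. Again by~\eqref{e:ball}, at most $2D^22^r$ of the terms have $v\in Z_x$. Hence all the sums in (c) are at most
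\[
\frac{4MD2^r}{q}+2D^22^r\le2^{m+2+u-r}+2^{1+2u+r}.
\]
Recall that $r\ge5u$, that $u\ge5$, and that $m\ge k-u\ge5r$. Each of the two terms is therefore at most $2^{m-3u-3}$. Their sum is less than $2^{m-3u}\le2^{\min\{k,m\}-2u}$. \qed

\section{An application to quantum-proof extractors}\label{s:app}

A countable group is \emph{hyperlinear} if its algebra embeds, preserving the trace, in a tracial ultraproduct of matrix algebras; see~\cite{pes}.

\begin{proof}[Proof of Theorem~\ref{t:fin}]
The proofs in Section~\ref{s:graphs} use only properties (a)--(c) and lists in the algebra $\mathbb C$. So it suffices to realize (a)--(c) by matrices when the group $\Gamma$ of Theorem~\ref{t:graph} is hyperlinear.

In the ultraproduct, represent each $Q_x$ by a sequence of projections $Q_x^{(i)}$ and each $B_w$ by a bounded sequence of positive matrices $B_w^{(i)}$. Tensor with identity matrices so that all the dimensions are multiples of $|S|$. The traces of $Q_x^{(i)}$ tend to $2^k/|S|$. We may thus change the ranks by a vanishing fraction of the dimension to make the traces exactly $2^k/|S|$.

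Next replace $B_w^{(i)}$ by
\[
B_w^{(i)}+\sum_{x:\ Q_x\le B_w}\bigl(Q_x^{(i)}-B_w^{(i)}\bigr)_+ ,
\]
where the subscript denotes the positive part. The added terms represent zero in the ultraproduct. The new matrix dominates $Q_x^{(i)}$ whenever $Q_x\le B_w$, so (b) holds for every $i$.

The size bound in (a) and the bounds in (c) are finitely many strict inequalities between traces. They hold in the ultraproduct, and therefore hold simultaneously for some $i$.
\end{proof}

\begin{remark}
Theorem~\ref{t:fin} needs hyperlinearity only for the groups of Lemma~\ref{l:group}. It would be interesting to know whether these particular groups have it. Another open question is whether the attacks at different scales can be combined. That would rule out a logarithmic seed in the tracial model even for a fixed error.
\end{remark}

\begin{thebibliography}{99}\small
\bibitem{bck} B.~Barak, S.~O.~Chan, P.~Kothari. Sum of squares lower bounds from pairwise independence. \emph{STOC}, 2015.
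\bibitem{bmvz} B.~Bauwens, A.~Makhlin, N.~Vereshchagin, M.~Zimand. Short lists with short programs in short time. arXiv:1301.1547.
\bibitem{bz} B.~Bauwens, M.~Zimand. Universal almost optimal compression and Slepian--Wolf coding in probabilistic polynomial time. arXiv:1911.04268.
\bibitem{bfas} M.~Berta, O.~Fawzi, V.~B.~Scholz. Quantum-proof randomness extractors via operator space theory. \emph{IEEE Trans. Inf. Theory} 63, 2017.
\bibitem{bfus} M.~Berta, F.~Furrer, V.~B.~Scholz. The smooth entropy formalism for von Neumann algebras. \emph{J. Math. Phys.} 57, 2016.
\bibitem{bh} M.~Bridson, A.~Haefliger. \emph{Metric Spaces of Non-Positive Curvature}. Springer, 1999.
\bibitem{cw} K.~Cheng, R.~Wu. Matrix samplers and quantum-proof extractors: their correspondence and almost-optimal constructions. arXiv:2610.37122.
\bibitem{cls} R.~Cleve, L.~Liu, W.~Slofstra. Perfect commuting-operator strategies for linear system games. \emph{J. Math. Phys.} 58, 2017.
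\bibitem{dpvr} A.~De, C.~Portmann, T.~Vidick, R.~Renner. Trevisan's extractor in the presence of quantum side information. \emph{SIAM J. Comput.} 41, 2012.
\bibitem{dkss} Z.~Dvir, S.~Kopparty, S.~Saraf, M.~Sudan. Extensions to the method of multiplicities, with applications to Kakeya sets and mergers. arXiv:0901.2529.
\bibitem{gkkrw} D.~Gavinsky, J.~Kempe, I.~Kerenidis, R.~Raz, R.~de Wolf. Exponential separation for one-way quantum communication complexity, with applications to cryptography. \emph{SIAM J. Comput.} 38, 2008.
\bibitem{guv} V.~Guruswami, C.~Umans, S.~Vadhan. Unbalanced expanders and randomness extractors from Parvaresh--Vardy codes. \emph{J. ACM} 56, 2009.
\bibitem{krs} R.~K\"onig, R.~Renner, C.~Schaffner. The operational meaning of min- and max-entropy. \emph{IEEE Trans. Inf. Theory} 55, 2009.
\bibitem{kt} R.~K\"onig, B.~Terhal. The bounded-storage model in the presence of a quantum adversary. \emph{IEEE Trans. Inf. Theory} 54, 2008.
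\bibitem{nn} J.~Naor, M.~Naor. Small-bias probability spaces: efficient constructions and applications. \emph{SIAM J. Comput.} 22, 1993.
\bibitem{pes} V.~Pestov. Hyperlinear and sofic groups: a brief guide. \emph{Bull. Symbolic Logic} 14, 2008.
\bibitem{rt} J.~Radhakrishnan, A.~Ta-Shma. Bounds for dispersers, extractors, and depth-two superconcentrators. \emph{SIAM J. Discrete Math.} 13, 2000.
\bibitem{rrv} R.~Raz, O.~Reingold, S.~Vadhan. Extracting all the randomness and reducing the error in Trevisan's extractors. \emph{J. Comput. Syst. Sci.} 65, 2002.
\bibitem{sta} J.~Stallings. Non-positively curved triangles of groups. In \emph{Group Theory from a Geometrical Viewpoint}, World Scientific, 1991.
\bibitem{teu} J.~Teutsch. Short lists for shortest descriptions in short time. arXiv:1212.6104.
\bibitem{tre} L.~Trevisan. Extractors and pseudorandom generators. \emph{J. ACM} 48, 2001.
\bibitem{zim} M.~Zimand. Short lists with short programs in short time -- a short proof. arXiv:1302.1109.
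\end{thebibliography}

\end{document}
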